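\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\parskip \medskipamount
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\one}{\mathbf{1}}

\title{A spectral formula for the cutoff profile of Glauber dynamics\\ from a typical configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies Glauber dynamics for spin systems on arbitrary graphs of bounded degree, assuming only a log-Sobolev inequality that is uniform in the boundary conditions. From all starting configurations outside a set of vanishing stationary measure, we prove that the total variation distance at time $t$ equals $\erf\sqrt{\frac18\log \Tr P_{2t}}+o(1)$. The eigenvalues therefore determine the cutoff time and the whole limit profile. The result covers the hard-core and Ising models throughout the tree uniqueness regime, matchings at every activity, and proper colorings with enough colors. For all these systems we deduce the sharp lower bound of $\frac12 n\log n-O(n)$ updates for the mixing time, without monotonicity.
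\end{abstract}

\section{Introduction}
The eigenvalues of a reversible Markov chain give upper bounds on its distance to equilibrium. Lower bounds and limit profiles usually require more, such as explicit eigenfunctions, symmetry or monotonicity. We show that for rapidly mixing spin systems nothing more is required, provided the starting configuration is typical. The eigenvalues then determine the total variation distance at all times, on every graph of bounded degree.

Let $G$ be a graph with vertex set $V$, $|V|=n$, and degrees at most $\Delta$, where $\Delta\ge2$. A spin system is a probability measure on $[q]^V$ of the form
$$\pi(\sigma)\propto\prod_{v\in V}w_v(\sigma_v)\prod_{u\sim v}w_{uv}(\sigma_u,\sigma_v)$$
with non-negative weights, so hard constraints are allowed. We work on the support of $\pi$ and assume that no spin is almost surely constant. For $A\subset V$ let $E_A$ be the conditional expectation given the spins outside $A$, and let $Q_v=1-E_{\{v\}}$. The Glauber dynamics resamples each spin at rate one. Its semigroup is $P_t=e^{-tH}$, where $H=\sum_vQ_v$.

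A \emph{pinned measure} on $A$ is the measure $\pi$ conditioned on a feasible configuration outside $A$. Our only assumption is that for every $A\subset V$, every pinned measure $\mu$ on $A$ and every function $f$,
\begin{equation}\label{LS}
\Ent_\mu(f^2)\le\kappa\sum_{v\in A}\mu\big((Q_vf)^2\big).
\end{equation}
This holds for the spectrally independent systems discussed in Section \ref{examples}. Throughout, $\Delta$, $q$ and $\kappa$ are fixed, and $n\to\infty$ along an arbitrary sequence of systems satisfying \eqref{LS}.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, and put
$$Z(\beta)=\Tr P_\beta=\sum_k e^{-\beta\lambda_k},\qquad d_x(t)=\|P_t(x,\cdot)-\pi\|_{TV}.$$
The classical $\ell^2$ bound reads $4\sum_x\pi(x)d_x(t)^2\le Z(2t)-1$. The main theorem replaces it by an asymptotic identity.

\begin{theorem}\label{main}
Under \eqref{LS},
$$\sum_x\pi(x)\,\sup_{t\ge0}\left|\,d_x(t)-\erf\sqrt{\frac{\log Z(2t)}{8}}\,\right|\longrightarrow0 .$$
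In particular, from all configurations outside a set of measure $o(1)$, the dynamics exhibits cutoff with a bounded window at the time $t_*$ defined by $Z(2t_*)=2$.
\end{theorem}

The formula comes from a limit theorem for the density $L_t(x,y)=P_t(x,y)/\pi(y)$.

\begin{theorem}\label{lognormal}
Assume \eqref{LS}, and let $t=t_n$ satisfy $\log Z(2t)\to\varsigma^2\in(0,\infty)$. Let $x$ and $y$ be independent samples of $\pi$. Then the conditional law of $\log L_t(x,y)$ given $x$ converges weakly, in probability, to the normal law with mean $-\varsigma^2/2$ and variance $\varsigma^2$. The mutual information between the states of the stationary chain at times $0$ and $t$ converges to $\varsigma^2/2$.
\end{theorem}

Since the worst start is at least as slow as a typical one, Theorem \ref{main} turns lower bounds on the trace into lower bounds on the usual mixing time. This gives the following uniform bound.

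\begin{theorem}\label{lower}
Assume \eqref{LS}. If $t=\frac12\log n-c$ with $c$ fixed, then
$$\max_x d_x(t)\ge\erf\sqrt{\tfrac18\log\big(1+2e^{2c}/\kappa\big)}-o(1).$$
\end{theorem}

Thus mixing takes $\frac12n\log n-O(n)$ updates, and independent spins show that the constant $\frac12$ is optimal. We do not prove cutoff from the worst start. The formula of Theorem \ref{main} cannot hold for every start, even for independent spins (see Section \ref{examples}).

\subsection{Literature and organization of the paper}
Hayes and Sinclair \cite{HS} proved that Glauber dynamics on bounded degree graphs needs $c_\Delta n\log n$ updates, with $c_\Delta\to0$ as $\Delta\to\infty$. Ding and Peres \cite{DP} obtained a bound independent of the degree for the ferromagnetic Ising model. Nestoridi \cite{N}, in a study of cutoff for hyperplane arrangement walks, gave a short proof of a lower bound at $\frac12n\log n-O(n)$ for all monotone systems. Her paper is the starting point of ours. Theorem \ref{lower} obtains the same constant with \eqref{LS} and bounded degree in place of monotonicity.

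The closest earlier work is by Lubetzky and Sly. In \cite{LS1,LS2} they derived worst-case cutoff from log-Sobolev inequalities on graphs of subexponential growth, using monotonicity or a rapidly coalescing grand coupling. The paper \cite{LS2} also proves an error function formula for product chains, extending the hypercube profile of \cite{DGM}. Theorem \ref{main} is an analogue of that formula for interacting systems. Information percolation \cite{LS3,LS4} gives bounded windows for the Ising model on lattices, and on all bounded degree graphs at sufficiently high temperature. Those papers also treat uniformly random starts, and Yang and Sly \cite{YS} adapted the method to the Potts model on the torus. The criteria of Salez \cite{Sal} and of Pedrotti and Salez \cite{PS1,PS2} give cutoff under curvature assumptions, or under a Poincar\'e inequality along the evolution, but they do not locate it. Spectral methods for limit profiles were developed in \cite{Tey,NO}, and they use the eigenfunctions as well as the eigenvalues. Bristiel \cite{Bri} found a profile for the Gaussian free field. We know of no published cutoff or profile theorem that covers the whole rapid mixing regime on graphs of exponential growth.

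Our proof treats $P_{2t}/Z(2t)$ as the thermal state of a quantum Hamiltonian $H$ at inverse temperature of order $\log n$. We show that this state behaves like an ideal gas with a bounded number of excitations. The particle picture for Glauber dynamics goes back to Minlos \cite{Min}, who developed it on lattices at high temperature. On an expander, locality is useful only up to time $\delta\log n$, a small fraction of the mixing time. We compare removing an excitation with inserting one, each for such a short time, and cover the time in between by complex interpolation.

Section \ref{prelim} collects the tools and Section \ref{examples} gives examples. Section \ref{one} studies the removal and insertion of one excitation. Section \ref{energy} proves that the thermal state has bounded energy. Section \ref{proofs} contains the proofs of Theorems \ref{main} and \ref{lognormal}, and Section \ref{last} contains the proof of Theorem \ref{lower}.

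\section{Preliminaries}\label{prelim}
Write $\ell=\log n$, $H_A=\sum_{v\in A}Q_v$, $\cE_A(f)=\langle f,H_Af\rangle$, $\cE=\cE_V$ and $\cE^+(f)=\cE(f)+\|f\|^2$. Norms without a subscript are $L^2$ norms with respect to $\pi$ in each variable. Let $(\phi_k)$ be a real orthonormal eigenbasis of $H$, with $\phi_0=1$.

The operators $E_A$ are orthogonal projections. By the Markov property, $E_AE_B=E_{A\cup B}$ when $A$ and $B$ are at distance at least two. Also, $E_Af$ depends only on the spins on which $f$ depends and on the spins adjacent to $A$. Let $B_v(r)$ be the ball of radius $r$ around $v$, which has at most $b(r)=\Delta^{r+1}$ vertices, and let $A_v(r,R)=B_v(R)\setminus B_v(r)$.

The radii and auxiliary times that we choose are positive constant multiples of $\ell$, rounded when necessary. We write $r\ll R$ if $r/\ell$ is sufficiently small in terms of $R/\ell$, $\Delta$, $q$ and $\kappa$. The constants $c,C>0$ never depend on these choices, while the terms $o(1)$ may. We always assume that $n$ is large.

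\subsection{The log-Sobolev inequality}
We recall standard consequences of \eqref{LS}; see \cite{BGL,DS}. Linearizing it gives
\begin{equation}\label{gap}
H_A\ge\gamma(1-E_A),\qquad \gamma=2/\kappa\le1 .
\end{equation}
Applying it to an indicator shows that, under any pinned measure, an event determined by $k$ spins has probability $0$ or at least $e^{-\kappa k}$. Hence
\begin{equation}\label{sup}
\|f\|_\infty\le e^\kappa\|f\|_p\quad\text{if $f$ depends on at most $p$ spins.}
\end{equation}

We use Gross's hypercontractivity theorem \cite{Gross} in the following form. If a reversible Markov generator $-H'$ satisfies $\Ent(f^2)\le\kappa'\langle f,H'f\rangle+m\|f\|^2$, then for $p>1$,
\begin{equation}\label{hyp}
\|e^{-sH'}\|_{p\to p'}\le e^{m/p},\qquad p'-1=(p-1)e^{4s/\kappa'} .
\end{equation}
The entropy inequality and \eqref{LS} give, for every function $W$,
\begin{equation}\label{pot}
\langle\psi,W\psi\rangle\le\kappa\,\cE(\psi)+\|\psi\|^2\log\pi(e^W).
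\end{equation}

Let $\sigma^v$ be obtained from $\sigma$ by resampling the spin at $v$, and put
\begin{align*}
\Gamma(f,g)(\sigma)&=\tfrac12\sum_v\E\big[(f(\sigma)-f(\sigma^v))(g(\sigma)-g(\sigma^v))\big],\\
\Gamma_+f(\sigma)&=\sum_v\E\big[(f(\sigma)-f(\sigma^v))_+^2\big].
\end{align*}
Both $\Gamma(f)=\Gamma(f,f)$ and $\Gamma_+f$ have mean $\cE(f)$. For $\theta>0$, \eqref{LS} gives
\begin{equation}\label{herbst}
\Ent(e^{\theta g})\le\tfrac14\kappa\theta^2\,\pi(e^{\theta g}\,\Gamma_+g).
\end{equation}
If $\Gamma_+g\le\varepsilon$ everywhere, Herbst's argument gives $\pi(g-\pi g>a)\le e^{-a^2/(\kappa\varepsilon)}$. Then \eqref{gap} and \eqref{pot} yield
\begin{equation}\label{conc}
\Var g\le C\varepsilon,\qquad\|(g-\pi g)_+\psi\|^2\le C\varepsilon\,\cE^+(\psi).
\end{equation}

Call a sequence of times $t=t_n$ \emph{critical} if $1+Z_0^{-1}\le Z(2t)\le Z_0$ for some constant $Z_0$. From now on $c$ and $C$ may depend on $Z_0$. By \eqref{gap},
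\begin{equation}\label{decay}
Z(\beta+s)-1\le e^{-\gamma s}(Z(\beta)-1).
\end{equation}
By \eqref{sup} and \eqref{hyp}, $Z(2t)\le\|P_t\|^2_{2\to\infty}\le e^{2\kappa}$ for $t\ge\kappa\ell/4$. Lemma \ref{trace}, whose proof uses only \eqref{gap}, gives a bound in the other direction. Together these show that critical times satisfy
$$\ell/3\le t\le C\ell .$$

\subsection{Locality}
The first lemma states that influence spreads at finite speed. For imaginary $z$ it is a version of the Lieb--Robinson bound \cite{LR}.

\begin{lemma}\label{speed}
Let $W\subset W'\subset V$ and $|z|\le s\ll r$. Either let $z\ge0$ and use the supremum norm, or let $z$ be imaginary and use the $L^2$ norm.
\begin{enumerate}
\item[(a)] If $f$ does not depend on the spins in $B_u(r)$, then $\|Q_ue^{-zH_W}f\|\le n^{-100}\|f\|$.
\item[(b)] If $f$ does not depend on the spins within distance $r$ of $W'\setminus W$, then $\|e^{-zH_{W'}}f-e^{-zH_W}f\|\le n^{-98}\|f\|$.
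\end{enumerate}
\end{lemma}
\begin{proof}
For $z\ge0$, run the dynamics with the same updates from two configurations that differ only at $u$. They can disagree outside $B_u(r)$ only if the sites of some path with $r$ steps from $u$ are updated in order. This has probability at most $(\Delta z)^r/r!$.

For imaginary $z$, put $a_u(s')=\|Q_ue^{\pm is'H_W}f\|$. Since $Q_u$ commutes with $Q_w$ unless $w\sim u$, differentiation gives $a_u(s')\le a_u(0)+\int_0^{s'}\sum_{w\sim u}a_w$. Iterating $r$ times gives $a_u(s')\le\|f\|(\Delta s')^r/r!$.

In both cases (a) follows from $s\ll r$. Part (b) follows from (a) by Duhamel's formula.
\end{proof}

A \emph{form} is a family $\omega=(\omega_v)_{v\in V}$ of functions with $Q_v\omega_v=\omega_v$, normed by $\|\omega\|^2=\sum_v\|\omega_v\|^2$. The gradient of $f$ is the form $\nabla f=(Q_vf)_v$. Thus $\nabla^*\omega=\sum_v\omega_v$ and $H=\nabla^*\nabla$. Put $\vec H=\nabla\nabla^*$, and let $\sP$ be the orthogonal projection onto the gradients. The forms $e_j=\lambda_j^{-1/2}\nabla\phi_j$, $j\ge1$, are an orthonormal basis of the range of $\sP$, and $\vec He_j=\lambda_je_j$.

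\begin{lemma}\label{dirichlet}
For all functions $f$, forms $\omega$ and sets $A,W\subset V$,
\begin{gather*}
\sum_v\cE(Q_vf)\le C\|Hf\|^2,\qquad \|\nabla^*\omega\|^2\le C\|\omega\|^2+\sum_v\cE(\omega_v),\\
\cE_W(E_Af)\le C\,\cE_{W\cup A}(f).
\end{gather*}
\end{lemma}
\begin{proof}
If $u$ and $v$ are not adjacent, then $\|Q_uQ_vf\|^2=\langle Q_uf,Q_vf\rangle$ and $\langle\omega_u,\omega_v\rangle=\langle Q_v\omega_u,Q_u\omega_v\rangle$. Adjacent pairs contribute at most $C\cE(f)\le C\|Hf\|^2$ and $C\|\omega\|^2$, respectively. This proves the first two bounds.

For the third, let $f_s=e^{-sH_A}f$. Non-adjacent pairs satisfy $\langle Q_uf_s,Q_wf_s\rangle\ge0$, so
$$\frac{d}{ds}\|Q_uf_s\|\le\sum_{w\in A,\,w\sim u}\|Q_wf_s\|.$$
Integrate over $s\ge0$, take the $\ell^2$ norm over $u\in W$, and use $\cE_A(f_s)\le e^{-2\gamma s}\cE_A(f)$.
\end{proof}

Next we approximate $\sP$ by local operators that preserve $\nabla^*\omega$ exactly. The reduction to a sparse random set of sites is modelled on the local-to-global and shattering arguments of \cite{AL,CLV}.

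\begin{lemma}\label{hodge}
Given a radius $r$, there are contractions $\sR$ and $\sR^v$, $v\in V$, on the space of forms with the following properties.
\begin{enumerate}
\item[(a)] $\|\sR-\sP\|\to0$ and $\nabla^*\sR^v=\nabla^*$.
\item[(b)] The matrix entry $\sR^v_{uv}$ is a polynomial in the operators $Q_w$, $w\in B_v(2r)$. It vanishes for $u\notin B_v(2r)$.
\item[(c)] If $\omega_v$ is the only non-zero entry of $\omega$ and it depends only on $B_v(r)$, then $\|\sR\omega-\sR^v\omega\|\le n^{-100}\|\omega\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $S\subset V$, let $C_S$ be the orthogonal projection onto the forms that are supported on $S$ and annihilated by $\nabla^*$. Explicitly,
$$C_S\omega=\omega_S-\big(\nabla H_S^{-1}\nabla^*\omega_S\big)_S,$$
where the subscript means restriction to $S$ and $H_S$ is inverted on its range. Note that $C_V=1-\sP$. If $\omega=C_S\omega$, then $\nabla^*\omega_{S\setminus v}=-\omega_v$, so \eqref{gap} gives
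$$\|C_{S\setminus v}\omega\|^2\ge\|\omega\|^2-(1+1/\gamma)\|\omega_v\|^2.$$
Start from $S=V$ and delete each site at rate one. By the last inequality, $\E\|C_S\omega\|^2$ decays at rate at most $1+1/\gamma$. So if $S$ contains each site independently with probability $\theta$, then $\E C_S\ge\theta^{1+1/\gamma}C_V$.

Take $k=\lfloor\sqrt\ell\rfloor$ independent copies $S_1,\dots,S_k$ and put
$$\sR=\E\big[(1-C_{S_k})\cdots(1-C_{S_1})\big]=(1-\E C_S)^k.$$
Define $\sR^v$ in the same way, with every $S_m$ intersected with $B_v(2r)$. Then (a) and (b) hold for every constant $\theta>0$.

Suppose that a form is supported on $W$ and depends only on $W$. Applying $C_S$ involves only the components of $S$ that meet $W$, and it enlarges $W$ by these components and their neighbors. So in (c) the two products agree on $\omega$, unless some self-avoiding path with $r$ vertices splits into consecutive, possibly empty, segments lying in $S_1,\dots,S_k$. This has probability at most $n\Delta^r\binom{r+k}{k}\theta^r$, which is at most $n^{-101}$ when the constant $\theta$ is small.
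\end{proof}

\subsection{Decoupling across an annulus}
Let $\cG_v(r,R)$ be the event that
\begin{equation}\label{good}
\left|\frac{\pi(\eta\mid\sigma_{V\setminus B_v(R)})}{\pi(\eta)}-1\right|\le\frac1\ell\quad\text{for all feasible configurations $\eta$ on $B_v(r)$.}
\end{equation}
It is determined by the spins at distance $R+1$ from $v$. We have not assumed any form of uniqueness, so this event may fail. The next two lemmas show that the failure is harmless.

\begin{lemma}\label{decouple}
Let $r\ll R$ and $b=b(r)$, and let $\mu$ be a pinned measure on a set containing $B_v(R)$. With $\mu$-probability at least $1-e^{-b^2}$,
$$\mu(\eta\mid\sigma_{V\setminus B_v(R)})=(1+O(1/b))\,\mu(\eta)\quad\text{for all $\eta$ on $B_v(r)$.}$$
\end{lemma}
\begin{proof}
Order the sites of $B_v(r)$. Fix $m$ and values $\eta_1,\dots,\eta_m$ of the first $m$ spins that have positive $\mu$-probability. Then $\nu=\mu(\cdot\mid\eta_{<m})$ is a pinned measure on some set $A$. Put $B=A\cap B_v(R)$ and $f=\one_{\eta_m}-\nu(\eta_m)$. Take $p=b^3$ and $s=Cr$. By \eqref{gap} and \eqref{hyp}, $\|e^{-sH_A}f\|_{L^p(\nu)}\le b^{-3}$. By Lemma \ref{speed},
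$$E_Bf=E_Be^{-sH_B}f=E_Be^{-sH_A}f+O(n^{-98}).$$
Markov's inequality gives $\nu(|E_Bf|>b^{-2})\le e^{-b^3}$. Outside this event, conditioning on $\sigma_{V\setminus B_v(R)}$ multiplies $\nu(\eta_m)\ge e^{-\kappa}$ by $1+O(b^{-2})$.

Now reveal the spins one at a time. If no such event occurred for the indices before $m$, then Bayes' formula shows that the outer configuration is at most twice as likely under $\mu$ as under $\nu$. So the total probability of failure is at most $2bq^be^{-b^3}$.
\end{proof}

\begin{lemma}\label{bad}
If $r\ll R$, then uniformly in $\psi$,
$$\sum_v\big\|\one_{\cG_v(r,R)^c}\,E_{A_v(r,R)}\psi\big\|^2=o(1)\,\cE^+(\psi).$$
\end{lemma}
\begin{proof}
Choose $r\ll r'\ll R$ and put $b=b(r)$. Let $\chi_v$ indicate that \eqref{good} fails when $R$ is replaced by $r'$ and $1/\ell$ by $1/(2\ell)$. Lemma \ref{decouple} gives $\pi(\chi_v)\le e^{-b^2}$.

The sum $\chi=\sum_v\chi_v$ satisfies $\Gamma_+\chi\le b(r'+1)^2\chi$. Put $a=\kappa b(r'+1)^2/4$ and $\Lambda(\theta)=\log\pi(e^{\theta\chi})$. Then \eqref{herbst} says that $(\Lambda/\theta)'\le a\Lambda'$, so $\Lambda(\theta)\le2\theta\pi(\chi)$ for $\theta=1/(2a)$. Take $p=2\ell/\theta$ and $s=Cr'$. Jensen's inequality and \eqref{hyp} give
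$$\pi(e^{\ell P_s\chi})\le\|P_se^{\theta\chi/2}\|_p^p\le e^{p\Lambda(\theta)/2}\le2.$$
By \eqref{pot},
\begin{equation}\label{chi}
\sum_v\langle\psi,(P_s\chi_v)\psi\rangle\le C\ell^{-1}\cE^+(\psi).
\end{equation}

Now let $\mu$ be a pinned measure on $B_v(R)$ whose boundary condition is not in $\cG_v(r,R)$. Lemma \ref{decouple}, applied to $\mu$ with radii $r$ and $r'$, gives $\mu(1-\chi_v)\le e^{-b^2}$. By Lemma \ref{speed}, $P_s(1-\chi_v)$ is uniformly close to $e^{-sH_{B_v(R)}}(1-\chi_v)$, whose $\mu$-mean is $\mu(1-\chi_v)$. So the event $\mathcal N=\{P_s\chi_v<1/2\}$ has $\mu$-probability at most $3e^{-b^2}$. Conditionally on any configuration on $B_v(r)$, it has probability at most $3e^{\kappa b-b^2}$. Split $\psi=\one_{\mathcal N}\psi+\one_{\mathcal N^c}\psi$ and apply the Cauchy--Schwarz inequality to the first part. This gives
$$\big\|\one_{\cG_v(r,R)^c}E_{A_v(r,R)}\psi\big\|^2\le6e^{\kappa b-b^2}\|\psi\|^2+4\langle\psi,(P_s\chi_v)\psi\rangle .$$
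Since $b$ is a positive power of $n$, the lemma follows from \eqref{chi}.
\end{proof}

\section{Examples}\label{examples}
Chen, Liu and Vigoda \cite{CLV} consider spin systems on bounded degree graphs that satisfy three conditions under every pinning:
\begin{itemize}
\item the dynamics is irreducible;
\item the non-zero one-site marginals are bounded below;
\item the largest eigenvalue of the influence matrix is bounded (spectral independence \cite{ALO}).
\end{itemize}
They prove that entropy then tensorizes approximately, that is, $\Ent_\pi f\le C\sum_v\pi(\Ent_vf)$, where $\Ent_v$ is the entropy in the spin at $v$. The lower bound on the marginals gives $\Ent_v(f^2)\le C\Var_vf$ \cite{DS}. The three conditions are inherited by pinned measures, so they imply \eqref{LS}. Our theorems therefore apply to the following models, with fixed parameters, on every sequence of graphs of maximum degree at most $\Delta$, where $\Delta\ge3$.

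\paragraph{The hard-core model.}
The conditions hold for every positive activity below the tree uniqueness threshold $(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$ \cite{CLV}.

\paragraph{The Ising model.}
They hold for $(\Delta-1)\tanh|\beta|<1$, for either sign of the interaction and any external field \cite{CLV}.

\paragraph{Matchings.}
The monomer-dimer model is the hard-core model on the line graph. The conditions hold at every activity \cite{CLV}.

\paragraph{Colorings.}
They hold for proper $q$-colorings when $q\ge11\Delta/6$ \cite{BCC}.

\paragraph{Independent spins.}
If the spins are independent with a common law $\mu$ of full support, then $Z(\beta)=(1+(q-1)e^{-\beta})^n$. At time $\frac12\log n+c$, Theorem \ref{main} gives the profile $\erf\big(e^{-c}\sqrt{(q-1)/8}\big)$. From the constant configuration with value $a$, the product formula of \cite{LS2} gives the same expression with $1/\mu(a)-1$ in place of $q-1$. So the exceptional set in Theorem \ref{main} is necessary.

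\section{Removing and inserting one excitation}\label{one}
Fix a critical sequence of times $t$, and write $L=L_t=\sum_ke^{-t\lambda_k}\phi_k(x)\phi_k(y)$ and $Z=Z(2t)$. Unless stated otherwise, operators act on a function of $(x,y)$ in the variable $y$. We have
$$\|L\|^2=Z,\qquad\cE(L)=Z\bar\lambda,\qquad\text{where }\ \bar\lambda=\bar\lambda(t)=\frac1Z\sum_k\lambda_ke^{-2t\lambda_k}\ge c .$$

Put $N=n^{\gamma/100}$. Fix once and for all a radius $R_0$ with $b(R_0)\le N$ and a time $s_0\ll R_0$. A \emph{system of radii} is a choice of $r_1\ll r_2\ll r_3\ll r_4\ll R_0$. Given one, define the orthogonal projections
\begin{align*}
\Pi_v&=E_{V\setminus B_v(r_2)},&\Pi_v'&=\one_{\cG_v(r_2,r_3)}E_{B_v(r_3)},\\
T_v&=\one_{\cG_v(r_2,r_3)}E_{A_v(r_2,r_3)},&T_v'&=\one_{\cG_v(2r_3,r_4)}E_{A_v(r_1,r_4)}.
\end{align*}
Thus $\Pi_v$ keeps the spins near $v$, and $\Pi_v'$ keeps the spins far from $v$. We think of $Q_vT_v'$ as detecting an isolated excitation at $v$. Lemma \ref{bad} and \eqref{gap} give
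\begin{gather}
\sum_v\|(E_{A_v(r_2,r_3)}-T_v)\psi\|^2+\sum_v\|(E_{A_v(r_1,r_4)}-T'_v)\psi\|^2=o(1)\,\cE^+(\psi),\label{TT}\\
\sum_v\|(1-\Pi'_v)\psi\|^2\le CN\cE^+(\psi).\label{outer}
\end{gather}

Define linear maps on tensor products by
$$m_v(f\otimes\psi)=(\Pi_vf)(\Pi_v'\psi),\qquad\cM(\omega\otimes\psi)=\sum_vm_v(\omega_v\otimes\psi).$$
The map $\cM$ inserts the form $\omega$ into the function $\psi$. The operator $m_vm_v^*$ is $T_v$ multiplied by the ratio in \eqref{good}, so
\begin{equation}\label{iso}
\|m_vm_v^*-T_v\|\le1/\ell .
\end{equation}

The central object of the proof is
$$X=\cM^*L.$$
It is a function of three configurations $(x,y',y)$, and it is a form in the variable $y'$. Its entries are $X_v=m_v^*Q_vL$, so
\begin{equation}\label{Xnorm}
\|X\|^2\le(1+1/\ell)\,Z\bar\lambda .
\end{equation}
On such functions consider the self-adjoint operator
$$\xi=\vec H_{y'}+H_y-H_x .$$
It measures the change of energy when an excitation is moved from $y$ to $y'$. For $0\le s\le t$, expanding in the bases $(e_j)$ and $(\phi_k)$ gives
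\begin{equation}\label{expand}
e^{-(t-s)\xi}\sP X=\sum_{j\ge1,\,k\ge0}e^{-(t-s)(\lambda_j+\lambda_k)}\,\big[P_s\cM(e_j\otimes\phi_k)\big](x)\;e_j(y')\,\phi_k(y).
\end{equation}

\subsection{Removal}
Suppose that $F(y)$ depends only on the spins in $B_v(2r_3)$ and outside $B_v(r_4)$, and that it vanishes outside $\cG_v(2r_3,r_4)$. Its \emph{lift} is
$$\widehat F(y',y)=F\big(y'_{B_v(2r_3)},\,y_{V\setminus B_v(r_4)}\big)$$
for $y\in\cG_v(2r_3,r_4)$, and zero otherwise. By \eqref{good} the lift is well defined and $\|\widehat F\|=(1+o(1))\|F\|$. The next lemma says that moving an isolated excitation conserves energy.

\begin{lemma}\label{removal}
Let the functions $F_v(x,y)$ satisfy $F_v=Q_vT_v'F_v$, and put $\omega=(\widehat F_v)_v$. If $s_1\ll r_1$, then uniformly in $|s|\le s_1$,
$$\langle e^{is\xi}\sP\omega,X\rangle=\sum_v\langle F_v,L\rangle+o(1)\,\|\omega\|\,(1+\|X\|).$$
\end{lemma}
\begin{proof}
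By Lemma \ref{hodge} with $r=r_1$, we may replace $\sP$ by $\sR$. Fix $v$ and $x$, write $F=F_v(x,\cdot)$, and let $\omega^v$ be the form whose only non-zero entry is $\widehat F$ at $v$. Below, $\approx$ means equality up to an error of norm $O(n^{-10})\|F\|$. We claim that
\begin{equation}\label{inter}
\cM\big(e^{is\vec H}\sR\otimes e^{isH}\big)\omega^v\approx e^{isH}F .
\end{equation}
The lemma follows by summing over $v$, applying $e^{-isH_x}$ and pairing with $L$, because $H_xL=H_yL$.

Put $U_s=\exp(isH_{B_v(2r_1)})$ and $U_s'=\exp(isH_{V\setminus B_v(r_4/2)})$. We have
$$e^{is\vec H}=1+i\int_0^s\nabla e^{is'H}\nabla^*\,ds'.$$
So by Lemmas \ref{speed} and \ref{hodge}, the argument of $\cM$ in \eqref{inter} is within $n^{-90}\|F\|$ of the form with entries $(\alpha_u\otimes U_s')\widehat F$, $u\in B_v(2r_1)$, where
$$\alpha_u=\sR^v_{uv}+i\int_0^sQ_uU_{s'}\,ds',\qquad\sum_u\alpha_uQ_v=U_sQ_v .$$
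Since $\|\cM\|\le2\sqrt n$, we may use this form instead. Its entries depend on $y'$ only in $B_v(2r_1+1)$, and on $y$ only outside $B_v(r_4/2-1)$. Therefore $m_u$ simply sets $y'=y$ and multiplies by the indicator of $\cG_u=\cG_u(r_2,r_3)$. So the left side of \eqref{inter} is
$$\approx\sum_{u\in B_v(2r_1)}\one_{\cG_u}\,\alpha_uU_s'F .$$

The indicator commutes with $\alpha_u$ and $U_s'$. Condition on a boundary condition in $\cG_v(2r_3,r_4)$ and on the spins in $B_v(r_1)$. By Lemma \ref{decouple}, the event $\cG_u^c$ then has probability at most $2e^{\kappa b(r_1)-b(r_2)^2}$. Hence $\|\one_{\cG_u^c}F\|\le n^{-100}\|F\|$, and the indicators can be dropped. What remains is $U_sU_s'F$, which is $\approx e^{isH}F$ by Lemma \ref{speed}(b).
\end{proof}

\subsection{Insertion}
Let $K=\sum_v\Pi_vQ_v$. The three bounds of Lemma \ref{dirichlet}, applied to the form $(\Pi_vQ_vf)_v$, give
\begin{equation}\label{K}
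\|Kf\|\le C\|Hf\|.
\end{equation}
The next lemma says that an inserted excitation is too spread out to interact with the others.

\begin{lemma}\label{insertion}
Let $0\le s\le s_0$ and $g_j=\lambda_j^{-1/2}e^{-(t-s)\lambda_j}K\phi_j$ for $j\ge1$. For all $f$ and $\psi$ the following hold.
\begin{enumerate}
\item[(a)] $\sum_v\|\Pi_vQ_vP_{t-s}f\|_\infty^2\le N^{-20}\|f\|^2$.
\item[(b)] $\sum_j\big\|e^{-(t-s)\lambda_j}P_s\cM(e_j\otimes\psi)-(P_sg_j)(P_s\psi)\big\|^2\le N^{-10}\cE^+(\psi)$.
\item[(c)] For every set $I$ of indices, the function $g=\big(\sum_{j\in I}(P_sg_j)^2\big)^{1/2}$ satisfies $\Gamma_+g\le N^{-10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $p=b(r_2)$ and $s'=Cr_2$, so that $\|P_{s'}\|_{2\to p}\le1$. Put $f'=P_{t-s-s'}f$ and $B=B_v(R_0)$. The operator $Q_vP_{s'}E_B$ has norm at most $n^{-100}$ on $L^\infty$ and at most $2$ on $L^1$. By interpolation it has norm at most $2n^{-50}$ on $L^p$. Since $\|f'\|_p\le\|f\|$, \eqref{sup} gives
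$$\|\Pi_vQ_vP_{t-s}f\|_\infty\le e^\kappa\|Q_vP_{s'}f'\|_p\le C\|(1-E_B)f'\|+Cn^{-50}\|f\|.$$
Now use $\sum_v\|(1-E_{B_v(R_0)})f'\|^2\le CN\cE(f')$. Since $t\ge\ell/3$, we have $\cE(f')\le N^{-30}\|f\|^2$.

(b), (c) Let $(a_j)$ be a unit vector. Then $\sum_ja_jg_j=KP_{t-s}f$ for a function $f$ with $\|f\|^2\le1/\gamma$, and
$$\sum_ja_j\big[g_j\psi-e^{-(t-s)\lambda_j}\cM(e_j\otimes\psi)\big]=\sum_v(\Pi_vQ_vP_{t-s}f)\,(1-\Pi_v')\psi .$$
At each configuration apply the Cauchy--Schwarz inequality and (a), and take the supremum over $(a_j)$. Integrating and using \eqref{outer}, we get
\begin{equation}\label{b1}
\sum_j\|g_j\psi-e^{-(t-s)\lambda_j}\cM(e_j\otimes\psi)\|^2\le CN^{-19}\cE^+(\psi).
\end{equation}

Let $0\le s'\le s_0$. By Lemma \ref{speed}(a), only the terms $v\in B_u(R_0)$ contribute to $Q_uP_{s'}KP_{t-s}f$, up to a uniform error $O(n^{-99})$. So (a) gives, at every configuration,
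\begin{equation}\label{Gam}
\Gamma\Big(\sum_ja_jP_{s'}g_j\Big)\le2\sum_u\|Q_uP_{s'}KP_{t-s}f\|_\infty^2\le N^{-15}.
\end{equation}
This proves (c), since $g$ is a supremum of such linear combinations.

By the Cauchy--Schwarz inequality for $\Gamma$, \eqref{Gam} also gives $\sum_j\Gamma(P_{s'}g_j,P_{s'}\psi)^2\le N^{-15}\Gamma(P_{s'}\psi)$ pointwise. Insert this in the identity
$$P_s(g_j\psi)-(P_sg_j)(P_s\psi)=2\int_0^sP_{s-s'}\Gamma(P_{s'}g_j,P_{s'}\psi)\,ds' .$$
The squared norms of the left sides then sum to at most $4s^2N^{-15}\cE(\psi)$. Together with \eqref{b1} this proves (b).
\end{proof}

Take $s=0$ and $I=\{j:\lambda_j\le M\}$, where $M\le\infty$. By \eqref{K},
$$\pi(g^2)\le C\sum_{j\in I}\lambda_je^{-2t\lambda_j}\le C\min(M,\bar\lambda).$$
By Lemma \ref{insertion}(c) and \eqref{conc}, $\|g\phi_k\|^2\le2\pi(g^2)+o(1)(1+\lambda_k)$. So \eqref{expand} and Lemma \ref{insertion}(b) give
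\begin{equation}\label{apriori}
\big\|\one_{\vec H\le M}\,e^{-t\xi}\sP X\big\|^2\le C\min(M,\bar\lambda)+o(\bar\lambda).
\end{equation}

\section{The energy is bounded}\label{energy}
This section rules out that the trace is dominated by a very large number of large eigenvalues.

\begin{proposition}\label{bounded}
Along every critical sequence of times, $\bar\lambda$ is bounded.
\end{proposition}

We first show that a positive fraction of the excitations have few others nearby. The reason is that crowded excitations can be located from a sparse sample, so they carry too little entropy.

\begin{lemma}\label{lonely}
There are a constant $M_0$ and a radius $R\ll R_0$ such that the functions
$$G_v=\one_{[0,M_0]}\big(H_{A_v(1,R)}\big)\,Q_vL$$
satisfy $\sum_v\|G_v\|^2\ge c\bar\lambda$.
\end{lemma}
\begin{proof}
Let $\mathsf S(\rho)=-\Tr\rho\log\rho$ denote the von Neumann entropy. The density matrix $\rho=P_{2t}/Z$ has
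$$\mathsf S(\rho)=2t\bar\lambda+\log Z\ge\tfrac23\ell\bar\lambda.$$

We begin with a general upper bound. For $D\subset V$ let $\Lambda$ be the $R$-neighborhood of $D$, and put
$$H'=\kappa\log b(R)\,H+\kappa\ell\,H_{V\setminus\Lambda}.$$
The hypothesis of \eqref{hyp} holds with $\kappa'=1/\log b(R)$ and $m=0$. Since $H_\Lambda\le|\Lambda|$, it also holds with $\kappa'=1/\ell$ and $m=\kappa|\Lambda|\le\kappa b(R)|D|$. Use the first for time $\frac14$, then the second for time $\frac14$, and then \eqref{sup}. This gives
$$\Tr e^{-H'}\le\|e^{-H'/2}\|_{2\to\infty}^2\le e^{2\kappa(|D|+1)}.$$
By the Gibbs variational principle, every density matrix $\rho'$ therefore satisfies
\begin{equation}\label{gibbs}
\mathsf S(\rho')\le CR\,\Tr\rho'H+\kappa\ell\,\Tr\rho'H_{V\setminus\Lambda}+2\kappa(|D|+1).
\end{equation}

Mark the sites independently with a small probability $\theta$, and let $S$ be the set of marked sites with no marked neighbor. The projections
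$$Y_D=\prod_{u\in D}Q_u\prod_{u\in S\setminus D}(1-Q_u),\qquad D\subset S,$$
are mutually orthogonal and sum to one. Put $p_D=\Tr\rho Y_D$ and $\rho_D=Y_D\rho Y_D/p_D$. A projective measurement does not decrease entropy, so
\begin{equation}\label{pinch}
\mathsf S(\rho)\le\sum_Dp_D\big(\log(1/p_D)+\mathsf S(\rho_D)\big)\le1+\sum_Dp_D\big(\ell|D|+\mathsf S(\rho_D)\big).
\end{equation}
The second inequality uses $\sum_Dn^{-|D|}\le e$.

We apply \eqref{gibbs} to each $\rho_D$ and average over $S$. The mean of $\sum_Dp_D|D|$ is at most $\theta\bar\lambda$. Only the sites in $B_v(1)$ can fail to commute with $Q_v$, so
$$\sum_DY_DQ_vY_D\le1-E_{B_v(1)}\le CH_{B_v(1)}.$$
Hence the first term of \eqref{gibbs} contributes at most $CR\bar\lambda$.

In the second term, the site $v$ appears only when $D\cap B_v(R)=\emptyset$. If $S\cap B_v(1)=\emptyset$, the sum of $Y_DQ_vY_D$ over such $D$ equals $Q_vE_{S\cap A}$, where $A=A_v(1,R)$. The other case has probability at most $C\theta$. Let $\mathsf N_v$ be the expectation of $E_{S\cap A}$ over $S$. Then \eqref{pinch} gives
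$$\tfrac23\ell\bar\lambda\le C(\theta\ell+R)\bar\lambda+\kappa\ell\sum_v\Tr\rho\,Q_v\mathsf N_v .$$
If $\theta$ and $R/\ell$ are small constants, it follows that $\sum_v\Tr\rho\,Q_v\mathsf N_v\ge c\bar\lambda$.

Split $A$ into $\Delta^2+1$ classes $W$, each with pairwise distances at least three. Within a class, the events $\{u\in S\}$ are independent and have probability at least $\theta/2$. So
$$0<\mathsf N_v\le\prod_{u\in W}\big(1-\tfrac\theta2Q_u\big)\le\big(1+\tfrac\theta2H_W\big)^{-1}.$$
Inversion reverses the order of positive operators. Invert, average over the classes, and invert again to get $\mathsf N_v\le(1+cH_A)^{-1}$. The spectrum of $H_A$ above $M_0$ thus contributes at most $C\bar\lambda/M_0$ to $\sum_v\Tr\rho\,Q_v\mathsf N_v$. Since $\|G_v\|^2=Z\Tr\rho\,Q_v\one_{[0,M_0]}(H_A)$, a large constant $M_0$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
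Let $J$ be a large constant. Choose $J$ systems of radii, one after another from the largest down, whose annuli $A_v(r_1,r_4)$ are disjoint subsets of $A_v(1,R)$. By \eqref{gap}, one of them satisfies
$$\sum_v\|(1-E_{A_v(r_1,r_4)})G_v\|^2\le CM_0\bar\lambda/J .$$
Use this system, and put $F_v=T_v'G_v$ and $\omega=(\widehat F_v)_v$. Note that $\langle G_v,L\rangle=\|G_v\|^2$ and $\langle F_v,L\rangle=\langle F_v,Q_vL\rangle$. So Lemma \ref{lonely} and \eqref{TT}, applied with $\psi=L$, show that $\sum_v\langle F_v,L\rangle\ge c\bar\lambda$ when $J$ is large.

We have $\|\omega\|^2\le C\bar\lambda$. Also, $\widehat F_v$ depends on $y'$ only in $B_v(r_1)$, and lifting commutes with $Q_u$ for $u$ in this ball. By the third bound of Lemma \ref{dirichlet}, the Dirichlet form of $\widehat F_v$ in $y'$ is at most $C\cE_{B_v(R)}(G_v)\le C\|G_v\|^2$. The second bound of that lemma now gives $\langle\omega,\vec H\omega\rangle\le C\bar\lambda$.

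Average Lemma \ref{removal} over $|s|\le s_1$. With $\sinc a=(\sin a)/a$, this gives
$$\langle\sinc(s_1\xi)\,\omega,\sP X\rangle\ge c\bar\lambda .$$
By \eqref{Xnorm}, the spectral subspaces $\{|\xi|>M/s_1\}$ and $\{\vec H>M\}$ contribute at most $C\bar\lambda/\sqrt M$. So for a large constant $M$, \eqref{apriori} gives
$$c\bar\lambda\le\big\|\one_{|\xi|\le M/s_1}\one_{\vec H\le M}\sP X\big\|^2\le e^{2Mt/s_1}\big(CM+o(\bar\lambda)\big).$$
The ratio $t/s_1$ is bounded, because only finitely many systems of radii are involved. Hence $\bar\lambda$ is bounded.
\end{proof}

We have $-\frac{d}{dt}\log Z(2t)=2\bar\lambda(t)$. Applying the proposition with $2Z_0$ in place of $Z_0$ gives a constant $\delta>0$ such that
\begin{equation}\label{moment}
Z(2t-\delta)=\sum_ke^{\delta\lambda_k}e^{-2t\lambda_k}\le2Z_0 .
\end{equation}
Since $L_t=(P_{\delta/4}\otimes P_{\delta/4})L_{t-\delta/2}$, hypercontractivity in each variable bounds $L$ in $L^p(\pi\otimes\pi)$ for some $p>2$. In particular, the square of $L$ is uniformly integrable.

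\section{The proofs of Theorems \ref{main} and \ref{lognormal}}\label{proofs}
Write $\E_y$ for integration in $y$ with respect to $\pi$. We now show that the gradient of $L$ is close to $L$ times a vector with small local entries and deterministic length. The exponential of a linear function has exactly this property.

\begin{proposition}\label{factor}
Along a critical sequence of times, there are radii, whose ratios to $\ell$ may tend to zero slowly, and functions $h^*_v(x,y)$ with the following properties. The bound \eqref{outer} holds, $h_v^*$ depends on $y$ only in $B_v(r_2)$, and
\begin{enumerate}
\item[(a)] $\sum_v\|Q_vL-h_v^*\,\Pi_v'L\|^2\to0$;
\item[(b)] $|h_v^*|\le N^{-4}$ and $\sum_v\E_y(h_v^*)^2\le C$ everywhere;
\item[(c)] $\sum_v\E_y(h_v^*)^2-\bar\lambda\to0$ in probability, for $x$ sampled from $\pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: $X$ is nearly annihilated by $\xi$.} Fix $0<\varepsilon<1$. Lemma \ref{dirichlet} and \eqref{moment} give $\sum_v\cE(Q_vL)\le C$. So among $C/\varepsilon^2$ systems of radii with disjoint annuli, one satisfies $\sum_v\|(1-E_{A_v(r_1,r_4)})Q_vL\|^2\le\varepsilon^2$. By \eqref{TT}, for this system
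\begin{equation}\label{isolated}
\sum_v\|(1-T_v)Q_vL\|^2\le\varepsilon^2+o(1),\qquad\sum_v\|(1-T'_v)Q_vL\|^2\le\varepsilon^2+o(1).
\end{equation}
Put $F_v=T_v'Q_vL$, $\omega=(\widehat F_v)_v$ and $a=\sum_v\|F_v\|^2=\sum_v\langle F_v,L\rangle$. Then $\|\omega\|^2=a+o(1)$ and $a\ge Z\bar\lambda-\varepsilon^2-o(1)$.

By \eqref{Xnorm}, \eqref{apriori} with $M=\infty$, and Proposition \ref{bounded},
\begin{equation}\label{strip}
\|e^{-z\xi}\sP X\|\le C\quad\text{for }0\le\operatorname{Re}z\le t .
\end{equation}
So the entire function $\varphi(z)=\langle e^{-z\xi}\sP X,\omega\rangle-a$ is bounded by a constant on this strip. By Lemma \ref{removal} it is $o(1)$ on the boundary segment $[-is_1,is_1]$, whose length is a fixed fraction of the width of the strip.

For fixed $M$, this segment has harmonic measure bounded below from every point $t/2+is$ with $|s|\le M^2t$. Since $\log|\varphi|$ is subharmonic, $\varphi=o(1)$ uniformly at these points. Averaging over them gives
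$$\big\langle\sinc(M^2t\xi)\,e^{-t\xi/2}\sP X,\omega\big\rangle=a+o(1).$$
Put $X^\circ=\one_{|\xi|\le1/(Mt)}\sP X$. By \eqref{strip},
$$a\le e^{1/(2M)}\|X^\circ\|\,\|\omega\|+C/M+o(1).$$
Let $M\to\infty$ slowly. Then $\|X^\circ\|^2\ge a-o(1)$. Since $X^\circ$ is an orthogonal projection of $X$, \eqref{Xnorm} gives
\begin{equation}\label{resonant}
\|X-X^\circ\|\le\varepsilon+o(1),\qquad\big|\,\|X\|^2-Z\bar\lambda\,\big|\le\varepsilon^2+o(1).
\end{equation}

On the spectral support of $X^\circ$ we have $t\xi=o(1)$. For $W=\sP X-X^\circ$, H\"older's inequality gives $\|e^{-(t-s)\xi}W\|\le\|e^{-t\xi}W\|^{1-s/t}\|W\|^{s/t}$. So whenever $s/t\in(0,1]$ is bounded below,
\begin{equation}\label{interp}
\|e^{-(t-s)\xi}\sP X-X\|\le C\varepsilon^{s/t}+o(1),
\end{equation}
and $C$ does not depend on $\varepsilon$.

\emph{Step 2: $X$ is nearly a product.} Fix a large $M'$ and take $s=\min\{s_0,(\log N)/(2M')\}$. Then $s/t$ is bounded below in terms of $M'$, independently of $\varepsilon$. With $g_j$ as in Lemma \ref{insertion}, define
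$$h(x,y')=\sum_{j\ge1}(P_sg_j)(x)\,e_j(y'),\qquad g(x)=\|h(x,\cdot)\|,$$
and write $hL$ for $h(x,y')L(x,y)$. By \eqref{expand} and Lemma \ref{insertion}(b),
\begin{equation}\label{product}
\big\|\one_{H_y\le M'}\big(e^{-(t-s)\xi}\sP X-hL\big)\big\|^2\le N^{-10}\sum_{\lambda_k\le M'}e^{-2(t-s)\lambda_k}(1+\lambda_k)\le CN^{-9}.
\end{equation}
The component $k=0$ and \eqref{strip} show that $\pi(g^2)=\|h\|^2\le C$.

Next we bound the parts with $H_y>M'$. By Lemma \ref{insertion}(c), \eqref{conc} and \eqref{moment},
$$\|\one_{H_y>M'}hL\|^2=\sum_{\lambda_k>M'}e^{-2t\lambda_k}\|g\phi_k\|^2\le Ce^{-\delta M'}+o(1).$$
On the spectral support of $X^\circ$ we have $H_x\ge H_y-1$. Moreover, as in \eqref{Xnorm},
$$\|\one_{H_x>M'-1}X\|^2\le2\sum_{\lambda_k>M'-1}\lambda_ke^{-2t\lambda_k}\le Ce^{-\delta M'/2}.$$
Together with \eqref{resonant}, \eqref{interp} and \eqref{product}, these bounds give
$$\|X-hL\|\le Ce^{-\delta M'/4}+C\varepsilon^{s/t}+o(1).$$
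Choose $M'$ large and then $\varepsilon$ small. By a diagonal argument we may let $M'\to\infty$ and $\varepsilon\to0$ so slowly that all terms $o(1)$ above still tend to zero, $s\to\infty$, and
$$\|X-hL\|\to0 .$$

\emph{Step 3: truncation.} Put $\mathsf m(x)=\E_yL(x,y)^2$. This function is uniformly integrable and has mean $Z$. By \eqref{conc},
\begin{equation}\label{gconc}
\Var g\to0,\qquad\pi\big((g-\pi g)_+^2\,\mathsf m\big)\to0 .
\end{equation}
Hence $\|hL\|^2=\pi(g^2\mathsf m)=(\pi g)^2Z+o(1)$. Comparing with \eqref{resonant}, we get $(\pi g)^2=\bar\lambda+o(1)$.

Integrating over $y$ gives $\|\E_yX-h\|\to0$. Since $\Pi_v$ fixes $X_v$ in the variable $y'$, it follows that $\sum_v\|h_v-\Pi_vh_v\|^2\to0$. For fixed $y'$,
$$\Pi_vh_v(\cdot,y')=P_sK\sum_ja_j\lambda_j^{-1}\phi_j,\qquad a_j=(\Pi_vQ_vP_{t-s}\phi_j)(y').$$
Lemma \ref{insertion}(a) gives $\sum_ja_j^2\le N^{-20}$. So \eqref{K} and \eqref{hyp} give $\|\Pi_vh_v\|_p\le CN^{-10}$ for every fixed $p$.

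Let $h_v^*$ equal $\Pi_vh_v$ where $|\Pi_vh_v|\le N^{-4}$ and $g(x)\le\pi g+1$, and let it be zero elsewhere. Taking $p$ large and using \eqref{gconc}, we get $\|h^*-h\|\to0$. This proves (b) and (c).

We also have $\|(h^*-h)(x,\cdot)\|\le2g(x)$. So \eqref{gconc} and the uniform integrability of $\mathsf m$ give $\|(h^*-h)L\|\to0$, and therefore $\|X-h^*L\|\to0$. Apply $m_v$ to the entry at $v$. By \eqref{iso} and \eqref{isolated}, this gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{lognormal}]
Let $\Psi$ be a smooth function on $[0,\infty)$ and put $\Phi(a)=a^2\Psi''(a)$. Suppose that $\Psi''$, $\Psi'''$, $\Phi$ and $\Phi'$ are bounded by a given constant. We claim that along every critical sequence of times, uniformly over such $\Psi$,
\begin{equation}\label{pde}
\frac{d}{dt}\E_y\Psi(L_t)=-\bar\lambda(t)\,\E_y\Phi(L_t)+o(1),
\end{equation}
where the error is measured in $L^1(\pi)$ in the variable $x$.

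Indeed, with $\Theta_v$ the average of $\Psi''$ between $E_{\{v\}}L$ and $L$,
$$-\frac{d}{dt}\E_y\Psi(L)=\sum_v\E_y[\Psi'(L)Q_vL]=\sum_v\E_y\big[\Theta_v(Q_vL)^2\big].$$
By Proposition \ref{factor}(a), we may replace $(Q_vL)^2$ by $(h_v^*)^2(\Pi_v'L)^2$.

The function $\Pi_v'L$ depends only on the spins outside $B_v(r_3)$ and vanishes outside $\cG_v(r_2,r_3)$. So for every $f\ge0$ with $f(0)=0$,
\begin{equation}\label{indep}
\E_y\big[(h_v^*)^2f(\Pi_v'L)\big]=(1+O(1/\ell))\,\E_y(h_v^*)^2\;\E_yf(\Pi_v'L).
\end{equation}
Let $\nu$ give weight $h_v^*(x,y)^2\pi(x)\pi(y)$ to the triple $(v,x,y)$. Its total mass is bounded. Take $f(a)=(a-M)_+^2$ in \eqref{indep} and use Jensen's inequality. This shows that $(\Pi_v'L)^2$ is uniformly integrable under $\nu$.

Put $\zeta_v=|L-\Pi_v'L|+|Q_vL|$. By \eqref{outer} and Proposition \ref{factor}(b),
$$\int\zeta_v^2\,d\nu\le N^{-8}\sum_v\|\zeta_v\|^2\le CN^{-7}.$$
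Since $|\Theta_v-\Psi''(\Pi_v'L)|\le C\min(1,\zeta_v)$, we may replace $\Theta_v$ by $\Psi''(\Pi_v'L)$. By \eqref{indep}, we arrive at $\sum_v\E_y(h_v^*)^2\,\E_y\Phi(\Pi_v'L)$. The same bound on $\sum_v\|\zeta_v\|^2$ lets us replace $\Phi(\Pi_v'L)$ by $\Phi(L)$. Proposition \ref{factor}(c) now gives \eqref{pde}.

Let $t$ be as in the theorem. Fix a small $\varepsilon>0$ and define $t'>t$ by $Z(2t')=1+\varepsilon$. By \eqref{decay}, $t'-t$ is bounded. Since \eqref{pde} holds along every critical sequence, it holds uniformly on $[t,t']$.

Let $\Psi$ be smooth with compact support. For $s\in[t,t']$ put $\Psi_s(a)=\E\Psi(aW_s)$, where $W_s$ has mean one and $\log W_s$ is normal with variance $\log Z(2t)-\log Z(2s)$. This variance has derivative $2\bar\lambda(s)$, so
$$\partial_s\Psi_s(a)=\bar\lambda(s)\,a^2\Psi_s''(a).$$
The functions $\Psi_s$ satisfy the bounds required for \eqref{pde}, uniformly in $s$. Hence $\frac{d}{ds}\E_y\Psi_s(L_s)=o(1)$. Integrating, and using $\|L_{t'}-1\|^2=\varepsilon$, we obtain in $L^1(\pi)$
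$$\E_y\Psi(L_t)=\E_y\Psi_{t'}(L_{t'})+o(1)=\E\Psi(W_{t'})+O(\sqrt\varepsilon)+o(1).$$
Letting $\varepsilon\to0$ proves the convergence in law. The mutual information is the mean of $L\log L$. It converges to $\varsigma^2/2$ because $\|L\|^2=Z$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $d_x(t)=\E_y(1-L_t)_+$. If $W$ has mean one and $\log W$ is normal with variance $\varsigma^2$, then $\E(1-W)_+=\erf(\varsigma/\sqrt8)$. So Theorem \ref{lognormal} gives the formula, in probability, at the time when $\log Z(2t)$ takes any fixed positive value. Such times exist because $Z(0)\to\infty$ by Lemma \ref{trace}.

Both $d_x(t)$ and $\erf\sqrt{\log Z(2t)/8}$ are non-increasing in $t$ and lie in $[0,1]$. A finite grid of values therefore gives uniform convergence in $t$. Finally, \eqref{decay} gives, for $c>0$,
$$Z(2t_*+2c)\le1+e^{-2\gamma c},\qquad Z(2t_*-2c)\ge1+e^{2\gamma c}.$$
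So there is cutoff at $t_*$ with a bounded window.
\end{proof}

\section{A uniform lower bound without monotonicity}\label{last}
To prove Theorem \ref{lower}, it remains to bound the trace from below.

\begin{lemma}\label{trace}
For every $\beta\ge0$ we have $Z(\beta)\ge1+\gamma ne^{-\beta}$.
\end{lemma}
\begin{proof}
For each $v$ choose a function $f_v$ of the spin at $v$ with mean zero and norm one. Then $\cE(f_v)=\|Q_vf_v\|^2\le1$. Jensen's inequality for the spectral measure of $f_v$ gives $\langle f_v,P_\beta f_v\rangle\ge e^{-\beta}$.

By \eqref{gap}, $\gamma\|\sum_va_vf_v\|^2\le\cE(\sum_va_vf_v)\le\sum_va_v^2$ for all coefficients $a_v$. By duality, $\sum_v\langle f_v,\phi_k\rangle^2\le1/\gamma$ for every $k$. Therefore
$$ne^{-\beta}\le\sum_{k\ge1}e^{-\beta\lambda_k}\sum_v\langle f_v,\phi_k\rangle^2\le\frac{Z(\beta)-1}{\gamma}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
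At $t=\frac12\log n-c$, Lemma \ref{trace} gives $Z(2t)\ge1+2e^{2c}/\kappa$. Now apply Theorem \ref{main}.
\end{proof}

\end{document}
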